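\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{task}[theorem]{Task}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\gH}{\mathsf{H}}
\newcommand{\gS}{\mathsf{S}}
\newcommand{\gT}{\mathsf{T}}
\newcommand{\CNOT}{\mathsf{CNOT}}
\newcommand{\mA}{\mathbf{A}}
\newcommand{\mB}{\mathbf{B}}
\newcommand{\mC}{\mathbf{C}}
\newcommand{\mE}{\mathbf{E}}
\newcommand{\mI}{\mathbf{I}}
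\newcommand{\mL}{\mathbf{L}}
\newcommand{\mM}{\mathbf{M}}
\newcommand{\mQ}{\mathbf{Q}}
\newcommand{\mR}{\mathbf{R}}
\newcommand{\mU}{\mathbf{U}}
\newcommand{\mV}{\mathbf{V}}
\newcommand{\mW}{\mathbf{W}}
\newcommand{\mY}{\mathbf{Y}}
\newcommand{\zero}{\mathbf{0}}

\title{Stabilizer Measurements in Subquadratic Time:\\
Speeding up Adaptive Gottesman--Knill Simulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\pagenumbering{roman}
\maketitle

\begin{abstract}
Stabilizer circuits consist of Clifford gates and measurements, and they can be
simulated classically by maintaining a matrix that describes the current state.
Since the 2004 algorithm of Aaronson and Gottesman, the cost on $n$ qubits has
been $O(n)$ per gate and $O(n^2)$ per measurement. Faster methods need the
measurements to come in a batch, the outcome to be determined, or the state to
be sparse.

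In this paper we break the quadratic bound without any of these assumptions. We
simulate $g$ gates and $m$ measurements in $O(n^2+gn+mn^{1.31})$ time, even if
every operation is chosen after all earlier outcomes have been seen. The
statistical error is $O(m2^{-\sqrt n})$. If the positions of the operations are
known in advance, and only their types are chosen adaptively, the amortized time
per operation drops to $O(n^{\omega-1+\eps})$. We also show that this second
bound, for circuits that start from a given graph state, cannot be improved
unless an entry of the solution of a linear system over $\F$ can be computed
faster than a matrix product.

Our algorithms store the signs of all stabilizers as one quadratic form and
replace the stabilizer generators by random parity checks. Both are blocks of a
single matrix, on which a measurement acts by two pivot steps. Such steps can be
delayed with techniques from dynamic matrix inversion.
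\end{abstract}

\newpage
\setcounter{tocdepth}{2}
\tableofcontents
\newpage
\pagenumbering{arabic}

\section{Introduction}
\label{sec:intro}

The Gottesman--Knill theorem \cite{Got98} says that circuits made of Hadamard,
phase and controlled-not gates and single-qubit measurements can be simulated
classically in polynomial time. This simulation is a basic tool for studying
quantum error correction \cite{Gid21}, measurements of graph states
\cite{AB06,GGKS24}, and circuits with few non-Clifford gates \cite{BSS16,CL26}.
In many of these uses the circuit is \emph{adaptive}: a decoder or some other
classical controller reads an outcome and only then decides what to do next. The
simulator is then a data structure that must answer each measurement before it
learns the next operation.

Aaronson and Gottesman \cite{AG04} gave such a data structure with $O(n)$ time
per gate and $O(n^2)$ time per measurement, where $n$ is the number of qubits.
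Later work improved the cost of a measurement in special cases. Simulators based
on graph states \cite{AB06} or quadratic form expansions \cite{BH22} are faster
while their representation stays sparse. Gidney \cite{Gid21} handles a
measurement in $O(n)$ time if its outcome is determined, but needs $O(n^2)$ time
if it is random. Guan and Regan \cite{GR19} use fast matrix multiplication to
compute output probabilities. Closest to our work, Gosset, Grier, Kerzner and
Schaeffer \cite{GGKS24} measure all $n$ qubits at once in $\tilde O(n^\omega)$
time, where $\omega$ is the exponent of matrix multiplication. Their algorithm
must know all measurement bases before it returns the first outcome. For general
adaptive circuits, to our knowledge, the best bound is still $O(n^2)$ per
measurement, including for recent simulators \cite{CL26,ult26}. The obstacle is
that one measurement can change $\Omega(n^2)$ bits of the usual description of
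the state.

We show that the quadratic cost can be avoided for all states and all adaptive
strategies, without making gates more expensive.

\begin{theorem}[Informal statement of Theorem~\ref{thm:online}]
\label{thm:informal}
An adaptive stabilizer circuit on $n$ qubits with $g$ gates and $m$ measurements
can be simulated online in $O(n^2+gn+mn^{1.31})$ time, with statistical error
$O(m2^{-\sqrt n})$.
\end{theorem}

The exponent $1.31$ uses the recent bounds on rectangular matrix multiplication
\cite{Ope26,Uzn26,ABZ26}. They are not needed to get below $n^2$: any bound
$\omega<3$ suffices for that. Theorem~\ref{thm:informal} comes with three further
results.
\begin{enumerate}[label=\Roman*,nosep]
\item If we know in advance \emph{where} the circuit acts, but not \emph{what}
it does there, the amortized time per operation is $O(n^{\omega-1+\eps})$.
\label{point:layout}
\item The speed-up carries over to circuits with a few non-Clifford gates.
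\label{point:magic}
\item Adaptive simulation is at least as hard as computing an entry of the
solution of a linear system over $\F$. \label{point:lower}
\end{enumerate}
We describe these below and prove them in Section~\ref{sec:applications}. All our
time bounds are amortized, and we make no claim about practical performance.

\paragraph{Circuits with a Known Layout}
A circuit with feed-forward is usually written down as a fixed list of
classically controlled operations. The qubits touched in each step are then known
from the start, while the control bits are not. For such circuits, $n$ adaptive
measurements cost $O(n^{\omega+\eps})$ time in total, down from $O(n^3)$. This is
the exponent that \cite{GGKS24} obtained for non-adaptive measurements, and it
gives Point~\ref{point:layout}.

\paragraph{Few Non-Clifford Gates}
A circuit with $t$ many $\gT$ gates can be simulated by keeping $t$ qubits as an
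explicit vector and the rest as a stabilizer code, see \cite{BSS16,CL26}. For
small $t$ the $O(n^2)$ bookkeeping per measurement dominates. We reduce the cost
of a measurement to $O(t(n^{1.31}+2^t))$, which gives Point~\ref{point:magic}.

\paragraph{Hardness}
A simulator only has to sample outcomes, so it is not clear that it needs linear
algebra at all. In fact, for qudits of odd prime dimension one can sample with
$O(1)$ field operations per step by following one random point of phase space
\cite{VFGE12}. For qubits, Grier and Schaeffer \cite{GS20} showed that an
interactive simulator can be rewound and confronted with the magic square, and
they deduced $\oplus\mathsf{L}$-hardness. We use their idea to give a linear-time
reduction from computing $u^\top\mA^{-1}v$ over $\F$. This gives
Point~\ref{point:lower}, and it matches the exponent in
Point~\ref{point:layout} unless that problem is easier than matrix
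multiplication. For unknown layouts a gap remains between the exponents
$\omega-1\le1.25$ and $1.31$.

\paragraph{Techniques and their origin}
Our main step is the reduction in Section~\ref{sec:reduction}. We replace the
stabilizer generators by a supply of random parity checks, and show that a
measurement uses up at most one check and leaves the others exactly uniform. We
store the signs as a quadratic form on \emph{all} Pauli operators, so that a
determined outcome is a single matrix entry. (Quadratic forms in the stabilizer
formalism go back to Dehaene and De Moor \cite{DM03}.) We then place both objects
as blocks in one matrix, so that one data structure maintains everything; van den
Brand \cite{Bra21} uses this device for general matrix formulas. The data
structures for that matrix adapt the delayed updates of Sankowski \cite{San04}
and of van den Brand, Nanongkai and Saranurak \cite{BNS19}, and the look-ahead
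recursion of \cite{SM10,Har09,BNS19}. We need a variant that also supports row
and column additions in linear time, so we include full proofs in
Appendix~\ref{sec:appendix}.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Misc}
Bold letters are matrices, over $\F$ unless stated otherwise. We write
$\mW_{I,J}$ for the submatrix with rows $I$ and columns $J$, a dot for the set of
all indices, and $e_i$ for a standard unit vector. The number of nonzero entries
of $\mA$ is $\nnz(\mA)$. Algorithms run on a word RAM with fair random bits, and
$\eps>0$ is an arbitrarily small constant.

An $n^a\times n^b$ matrix and an $n^b\times n^c$ matrix can be multiplied in
$O(n^{\omega(a,b,c)+\eps})$ time. The exponent $\omega(a,b,c)$ is symmetric in its
arguments and $\omega=\omega(1,1,1)$. The following bound, which builds on
\cite{Ope26,Uzn26}, is used only to obtain numerical exponents.

\begin{theorem}[{\cite[Theorem 1.2]{ABZ26}}]
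\label{thm:rect}
Over every field, if $a\ge b\ge c>0$ and $c(a+b)>ab$, then
$\omega(a,b,c)\le(ab+bc+ca)^2/(4abc)$. In particular $\omega\le9/4$.
\end{theorem}

\paragraph{Online simulation}
We write $\gH$, $\gS=\diag(1,i)$ and $\CNOT$ for the generators of the Clifford
group, and $X_j,Z_j$ for the Pauli operators on qubit $j$.

\begin{definition}
In the \emph{online simulation problem}, $n$ qubits start in the state
$\ket{0^n}$, unless another initial state is specified. A controller issues
operations one at a time. Each is a gate $\gH$, $\gS$ or $\CNOT$, or a measurement
of one qubit in the standard basis. Measured qubits remain available. The
simulator must return each outcome before it receives the next operation.

The controller is computationally unbounded and sees the outcomes, but not the
internal state of the simulator. The simulator has \emph{error} $\delta$ if, for
every controller, the transcript of operations and outcomes is within total
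variation distance $\delta$ of the transcript given by quantum mechanics.
\end{definition}

Other stabilizer operations reduce to these. For example, measuring a Pauli
operator of weight $w$ takes $O(w)$ gates and one measurement.

\paragraph{Real circuits}
We remove complex numbers as in \cite{RG02}. Add one qubit and represent a state
$\psi$ by
$(\operatorname{Re}\psi)\otimes\ket0+(\operatorname{Im}\psi)\otimes\ket1$. The
gates $\gH$ and $\CNOT$ and the measurements act on the encoded state as they do
on $\psi$, with the same outcome probabilities. The gate $\gS$ on qubit $j$
becomes the matrix $XZ$ on the extra qubit, controlled by qubit $j$. This is a
product of two $\CNOT$ and two $\gH$ gates. So we may assume that all states are
real and that the only gates are $\gH$ and $\CNOT$. We call such circuits
\emph{real}.

\paragraph{Stabilizers, signs and checks}
For $y=(a,b)\in\F^n\times\F^n$ let $P(y)=\prod_jX_j^{a_j}\prod_jZ_j^{b_j}$. We
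write $\mathsf{x}_j$ and $\mathsf{z}_j$ for the indices of the coordinates $a_j$
and $b_j$. The matrices $P(y)$ are orthogonal and form a basis of the real
$2^n\times2^n$ matrices. They satisfy $P(y)P(y')=\pm P(y+y')$. Two of them commute
if the symplectic form $a^\top b'+b^\top a'$ vanishes, and they anticommute
otherwise.

For a real unit vector $\psi$ define
\[
\cS(\psi)=\{y : P(y)\psi=\pm\psi\},\qquad
\cC(\psi)=\{c : c^\top y=0\text{ for all }y\in\cS(\psi)\}.
\]
We call the elements of $\cC(\psi)$ \emph{checks}. The \emph{sign function}
$\sigma_\psi:\cS(\psi)\to\F$ is given by $P(y)\psi=(-1)^{\sigma_\psi(y)}\psi$.
The set $\cS(\psi)$ is a subspace on which the symplectic form vanishes, so its
dimension is at most $n$. We call $\psi$ a \emph{stabilizer state} if the
dimension is exactly $n$. In that case $\dim\cC(\psi)=n$, and
\begin{align}
\psi^\top P(y)\psi=0\quad\text{for all }y\notin\cS(\psi),
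\label{eq:zero}
\end{align}
because $P(y)$ then anticommutes with $P(y')$ for some $y'\in\cS(\psi)$.

\paragraph{Graph states}
We identify a simple graph with its adjacency matrix $\Gamma$. Let
$f_\Gamma(a)=\sum_{i<j}\Gamma_{ij}a_ia_j$. The graph state is
$\ket\Gamma=2^{-n/2}\sum_{s\in\F^n}(-1)^{f_\Gamma(s)}\ket s$. From
$f_\Gamma(s+a)=f_\Gamma(s)+f_\Gamma(a)+a^\top\Gamma s$ we get
\begin{align}
\cS(\ket\Gamma)=\{(a,\Gamma a):a\in\F^n\},\quad
\cC(\ket\Gamma)=\{(\Gamma w,w):w\in\F^n\},\quad
\sigma_{\ket\Gamma}(a,\Gamma a)=f_\Gamma(a).
\label{eq:graph}
\end{align}

\section{Reducing Measurements to Pivots}
\label{sec:reduction}

In this section we reduce online simulation to the following problem, which does
not involve quantum states.

\begin{task}[Pivot problem]
\label{task:pivot}
Maintain a given matrix $\mW\in\F^{N\times N}$ under these operations.
\begin{itemize}[nosep]
\item \textsc{Add}: add one row to another row, or one column to another column.
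\item \textsc{Toggle}$(i,j)$: add $1$ to the entry $\mW_{i,j}$.
\item \textsc{Pivot}$(i,j)$: set $\mW\leftarrow\mW+\mW_{\cdot,j}\mW_{i,\cdot}$.
\item \textsc{Query}$(i,J)$: return $\mW_{i,J}$.
\item \textsc{Export}: return $\mW$.
\end{itemize}
\end{task}

\begin{theorem}
\label{thm:reduction}
Let $\rho=\lceil\sqrt n\rceil$ and $N=7n$. Real circuits on $n$ qubits can be
simulated online in \emph{epochs}. Each epoch uses one instance of
Task~\ref{task:pivot}. It may be ended at any time and contains at most $n$
measurements. The costs are as follows.
\begin{itemize}[nosep]
\item A gate takes $O(1)$ calls to \textsc{Add} and \textsc{Toggle}.
\item A measurement takes $O(1)$ such calls, at most two calls to \textsc{Pivot},
at most two calls to \textsc{Query} with $|J|\le\rho$, and $O(\rho)$ further
time.
\item Computing the matrix for the next epoch takes one \textsc{Export} and
$O(n^{\omega+\eps})$ time.
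\item Computing the matrix for the first epoch takes $O(n^2)$ time. If some of
the qubits start in a given graph state, it takes $O(n^{\omega+\eps})$ time.
\end{itemize}
With at most $m$ measurements and $h$ changes of epoch, the error is at most
$m2^{-\rho}+h2^{-n}$.
\end{theorem}

The simulator represents the state in the following way.

\begin{definition}
A \emph{sketch} of an $n$-qubit stabilizer state $\psi$ is a random pair
$(\mQ,\mM)$ with $\mQ\in\F^{2n\times2n}$ such that
\begin{itemize}[nosep]
\item $y^\top\mQ y=\sigma_\psi(y)$ for all $y\in\cS(\psi)$, and
\item the columns of $\mM$ are independent and uniformly distributed on
$\cC(\psi)$.
\end{itemize}
\end{definition}

We give an example of how a measurement acts on these data. For the Bell state
$(\ket{00}+\ket{11})/\sqrt2$, the checks are spanned by the linear forms
$a_1+a_2$ and $b_1+b_2$, and we can take $\mQ=\zero$. Measure the second qubit.
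The check $b_1+b_2$ involves $b_2$, so $Z_2$ is not a stabilizer up to sign, and
the outcome $r$ is uniform. Add the term $rb_2^2$ to the quadratic form. Then use
the check to substitute $b_2:=b_1$ everywhere, and set $a_2:=0$. What remains is
the check $a_1$ and the form $rb_1^2$. They describe $\ket r$, which is the
correct state of the first qubit.

As in the example, each operation will be a linear substitution together with at
most one toggled entry. The next lemma says that substitutions preserve sketches.

\begin{lemma}
\label{lem:pullback}
Let $\psi,\psi'$ be stabilizer states and let $\mL$ be a linear map such that
$\cS(\psi')=\{y:\mL y\in\cS(\psi)\}$. Then $\mL^\top$ maps $\cC(\psi)$ onto
$\cC(\psi')$. If moreover $\sigma_{\psi'}(y)=\sigma_\psi(\mL y)$ on $\cS(\psi')$
and $(\mQ,\mM)$ is a sketch of $\psi$, then $(\mL^\top\mQ\mL,\mL^\top\mM)$ is a
sketch of $\psi'$.
\end{lemma}

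\begin{proof}
A vector $y$ is orthogonal to $\mL^\top\cC(\psi)$ if and only if $\mL y$ is
orthogonal to $\cC(\psi)$, that is, if and only if $y\in\cS(\psi')$. Hence
$\mL^\top\cC(\psi)=\cC(\psi')$. The second claim follows because a surjective
linear map sends the uniform distribution to the uniform distribution.
\end{proof}

We now determine the substitution for a measurement after which the measured
qubit is discarded.

\begin{lemma}
\label{lem:measure}
Let $\psi$ be a stabilizer state on $n$ qubits, let $j$ be a qubit, and let
$p=\mathsf{z}_j$. Let $\iota:\F^{2n-2}\to\F^{2n}$ insert zeros at $\mathsf{x}_j$
and $\mathsf{z}_j$. Measure qubit $j$ and let $\psi'$ be the resulting state of
the other qubits.
\begin{enumerate}[label=(\alph*),nosep]
\item If $e_p\in\cS(\psi)$, the outcome is $\sigma_\psi(e_p)$. The state $\psi'$
is a stabilizer state, and $\mL=\iota$ satisfies both hypotheses of
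Lemma~\ref{lem:pullback}.
\item If $e_p\notin\cS(\psi)$, the outcome is uniform. Let $c$ be any check with
$c_p=1$ and let $\mR=\mI+e_pc^\top$. For outcome $0$, the state $\psi'$ is a
stabilizer state, and $\mL=\mR\iota$ satisfies both hypotheses of
Lemma~\ref{lem:pullback}.
\end{enumerate}
\end{lemma}

\begin{proof}
If qubit $j$ of a state $\phi$ is $\ket r$ and the other qubits are in the state
$\psi'$, then
\begin{align}
\cS(\phi)=\iota\,\cS(\psi')\oplus\langle e_p\rangle
\quad\text{and}\quad
\sigma_{\psi'}(y)=\sigma_\phi(\iota y).
\label{eq:product}
\end{align}
In case (a), $\psi$ is an eigenvector of $Z_j=P(e_p)$, so the claim is
\eqref{eq:product} for $\phi=\psi$.

In case (b) the outcome is uniform by \eqref{eq:zero}. After outcome $0$ the state
is $\phi=(I+Z_j)\psi/\sqrt2$. Let $\cS_0$ consist of the $x\in\cS(\psi)$ whose
coordinate $\mathsf{x}_j$ is zero. Its dimension is at least $n-1$. For
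$x\in\cS_0$ the operator $P(x)$ commutes with $Z_j$, and $P(x+e_p)=P(x)Z_j$.
Since $Z_j\phi=\phi$, we get
\[
P(x+\lambda e_p)\phi=(-1)^{\sigma_\psi(x)}\phi
\quad\text{for all }x\in\cS_0,\ \lambda\in\F .
\]
As $e_p\notin\cS_0$, these vectors $x+\lambda e_p$ form a space of dimension at
least $n$. So $\cS(\phi)=\cS_0\oplus\langle e_p\rangle$, and by
\eqref{eq:product} $\psi'$ is a stabilizer state.

Let $y\in\cS(\psi')$ and write $\iota y=x+\lambda e_p$ with $x\in\cS_0$. We have
$c^\top x=0$ and $c_p=1$, so $\mR\iota y=x\in\cS(\psi)$ and
$\sigma_{\psi'}(y)=\sigma_\psi(x)$. Conversely, let $\mR\iota y\in\cS(\psi)$. The
map $\mR$ changes only coordinate $p$. Hence $\mR\iota y\in\cS_0$ and
$\iota y\in\cS_0\oplus\langle e_p\rangle=\cS(\phi)$, which means
$y\in\cS(\psi')$.
\end{proof}

The matrix $\mR$ contains the dense vector $c$, which we cannot afford to compute
for every measurement. We therefore arrange that $c$ is both a row and a column of
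the matrix in Task~\ref{task:pivot}. It can then be referred to by its index.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
At the start of an epoch we add $n$ ancilla qubits in the state $\ket0$. To
measure a qubit of the circuit, we apply a $\CNOT$ from it to the next unused
ancilla, measure that ancilla, and discard it. This has the same outcome
distribution and the same effect on the state.

Let $\psi$ be the state of the circuit qubits and the remaining ancillas. We
maintain a sketch $(\mQ,\mM)$ of $\psi$ as the block matrix
\[
\mW=\begin{bmatrix}\mQ&\mM\\ \mM^\top&\zero\end{bmatrix}.
\]
At the start of an epoch $\mM$ has $3n$ columns, so $\mW$ has size $4n+3n=N$.
During the epoch we delete some indices. Deleted indices stay in the data
structure, but we never pass them to an operation. They then have no influence on
the entries at live indices, so we can ignore them. Replacing $(\mQ,\mM)$ by
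$(\mL^\top\mQ\mL,\mL^\top\mM)$ amounts to
\begin{align}
\mW\leftarrow\diag(\mL^\top,\mI)\cdot\mW\cdot\diag(\mL,\mI).
\label{eq:subst}
\end{align}

Below we declare some events to be \emph{failures}. We prove the following
invariant by induction: conditioned on any transcript and on no failure so far,
$(\mQ,\mM)$ is a sketch of the state that belongs to this transcript. The
controller chooses its next operation from the transcript and its own randomness,
so conditioning on that choice does not affect the invariant.

\paragraph{Gates}
Let $U$ be the $\CNOT$ from $i$ to $j$. Then $UP(y)U^\top=P(\mL y)$, where $\mL$
adds $a_i$ to $a_j$ and adds $b_j$ to $b_i$. Since $\mL^2=\mI$,
Lemma~\ref{lem:pullback} applies to $\psi'=U\psi$. The update \eqref{eq:subst}
takes four calls to \textsc{Add}.

Let $U$ be $\gH$ on qubit $j$. Then $UP(y)U^\top=(-1)^{a_jb_j}P(\mL y)$, where
$\mL$ swaps $a_j$ and $b_j$. So the first hypothesis of Lemma~\ref{lem:pullback}
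holds, and $\sigma_{U\psi}(y)=\sigma_\psi(\mL y)+a_jb_j$. We perform
\eqref{eq:subst} with six calls to \textsc{Add} and then call
\textsc{Toggle}$(\mathsf{x}_j,\mathsf{z}_j)$.

We will also use the gate $X_j$. It does not change $\cS(\psi)$ and adds
$b_j=b_j^2$ to the sign function, so it is
\textsc{Toggle}$(\mathsf{z}_j,\mathsf{z}_j)$.

\paragraph{Choosing the case}
Let $j$ be the ancilla to be measured and let $p=\mathsf{z}_j$. We query row $p$
at the first $\rho$ live columns of $\mM$. If all these entries are zero, we treat
the outcome as determined. Otherwise we treat it as random.

If $e_p\in\cS(\psi)$, every check is zero at $p$, so the decision is always right.
If $e_p\notin\cS(\psi)$, exactly half of the checks are zero at $p$. The decision
is then wrong with probability $2^{-\rho}$, and this is a failure.

\paragraph{Determined outcome}
We query and return $\mQ_{p,p}=\sigma_\psi(e_p)$, and delete the indices
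$\mathsf{x}_j$ and $\mathsf{z}_j$. This deletion is \eqref{eq:subst} for
$\mL=\iota$. The invariant follows from Lemmas~\ref{lem:measure}(a)
and~\ref{lem:pullback}.

\paragraph{Random outcome}
Let $c$ be the first live column of $\mM$ with $c_p=1$, and let $k$ be its index
in $\mW$. We return a fresh uniform bit $r$. If $r=1$ we apply $X_j$, because
outcome $1$ on $\psi$ leaves the other qubits in the same state as outcome $0$ on
$X_j\psi$. It remains to treat outcome $0$. We call
\[
\textsc{Pivot}(p,k)\quad\text{and then}\quad\textsc{Pivot}(k,p).
\]
Column $k$ of $\mW$ is $c$ followed by zeros. So the first call multiplies $\mW$
from the left by $\diag(\mI+ce_p^\top,\mI)=\diag(\mR^\top,\mI)$. It does not
change row $k$, which is $c^\top$ followed by zeros. So the second call multiplies
from the right by $\diag(\mR,\mI)$. Finally we delete $\mathsf{x}_j$,
$\mathsf{z}_j$ and $k$. Altogether we have performed \eqref{eq:subst} for
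$\mL=\mR\iota$ and dropped one column of $\mM$. By Lemma~\ref{lem:measure}(b), the
new $\mQ$ gives the correct signs.

To see that the remaining columns are uniform, condition on $k$ and $c$. Before
the update, the other columns are independent. Those after $k$ are uniform on
$\cC(\psi)$, and those before $k$ are uniform on
$\cC_0=\{c'\in\cC(\psi):c'_p=0\}$. By Lemma~\ref{lem:pullback}, $\mL^\top$ maps
$\cC(\psi)$ onto $\cC(\psi')$. It also maps $\cC_0$ onto $\cC(\psi')$, because
$\cC(\psi)=\cC_0\oplus\langle c\rangle$ and $\mR^\top c=c+c_pc=0$. Hence the new
columns are independent and uniform on $\cC(\psi')$, for every value of $k$, $c$
and $r$. Not failing only means that $k$ is among the first $\rho$ live columns,
so the invariant holds.

\paragraph{Starting an epoch}
A qubit $j$ in the state $\ket0$ is added to a sketch as follows. Pad $\mQ$ with
zeros, and give $\mM$ a uniformly random row $\mathsf{x}_j$ and a zero row
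$\mathsf{z}_j$. This is correct by \eqref{eq:product}. In particular, the first
matrix for the all-zero state is built in $O(n^2)$ time.

At the end of an epoch we export $\mW$ and delete the unused ancillas by
Lemma~\ref{lem:measure}(a). Now $\cC(\psi)$ has dimension $n$, and at least $2n$
columns of $\mM$ are left. We declare a failure if they do not span $\cC(\psi)$.
A union bound over the hyperplanes of $\cC(\psi)$ shows that this has probability
at most $2^n2^{-2n}=2^{-n}$. We multiply $\mM$ from the right by a fresh uniform
matrix with $3n$ columns, in $O(n^{\omega+\eps})$ time. If there was no failure,
the product has independent uniform columns in $\cC(\psi)$. Then we add $n$ new
ancillas. For a graph state, \eqref{eq:graph} provides $\mQ$ and a basis of the
checks, and we proceed in the same way.

\paragraph{Error}
Couple the simulator with the quantum process by giving both the same controller
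randomness and the same bit for each uniform outcome. The two transcripts agree
until the first failure. By the invariant and a union bound, a failure occurs with
probability at most $m2^{-\rho}+h2^{-n}$.
\end{proof}

\section{Applications}
\label{sec:applications}

We now combine Theorem~\ref{thm:reduction} with data structures for
Task~\ref{task:pivot}. Section~\ref{sec:online} treats fully adaptive circuits and
Section~\ref{sec:layout} treats circuits with a known layout. In
Section~\ref{sec:magic} we add non-Clifford gates. Section~\ref{sec:lower} contains
the reduction from linear systems.

\subsection{Fully Adaptive Circuits}
\label{sec:online}

We use the following data structure, which is proven in
Appendix~\ref{sec:appendix}.

\begin{lemma}
\label{lem:online}
Let $1/2\le b\le a\le1$ and
\[
\mu(a,b)=\max\{a+b,\ \omega(1,a,b)-b,\ \omega(1,1,a)-a\}.
\]
Task~\ref{task:pivot} can be solved deterministically with $O(N^2)$ time for
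initialization, $O(N)$ time for \textsc{Add} and \textsc{Toggle}, $O(N^{a+b})$
time for \textsc{Query} with $|J|\le N^b$, $O(N^{\mu(a,b)+\eps})$ amortized time
for \textsc{Pivot}, and $O(N^{\omega+\eps})$ time for \textsc{Export}.
\end{lemma}

\begin{theorem}[Formal variant of Theorem~\ref{thm:informal}]
\label{thm:online}
Let $1/2\le b\le a\le1$. The online simulation problem with at most $g$ gates and
$m$ measurements can be solved with error $m2^{1-\sqrt n}$ in time
\[
O(n^2+gn+mn^{\mu(a,b)+\eps}).
\]
The simulator need not know $g$ or $m$. For a suitable choice of $a$ and $b$, the
time is $O(n^2+gn+mn^{1.31})$.
\end{theorem}

\begin{proof}
Pass to a real circuit and apply Theorem~\ref{thm:reduction}, ending an epoch only
when its ancillas are used up. There are at most $m/n$ changes of epoch, which
gives the error bound. We solve Task~\ref{task:pivot} with Lemma~\ref{lem:online}.
All queries are admissible because $\rho\le\sqrt N\le N^b$. A gate costs $O(n)$ and
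a measurement costs $O(n^{\mu(a,b)+\eps})$ amortized time. The changes of epoch add
$O(n^{\omega-1+\eps})$ per measurement. This is within the bound, since splitting a
square product into rectangular ones shows $\omega\le\omega(1,1,a)+1-a$.

For $a=0.8067$ and $b=0.5032$ we have $a+b=1.3099$, and Theorem~\ref{thm:rect}
gives
\[
\omega(1,a,b)-b\le\frac{(a+b+ab)^2}{4ab}-b<1.30997,\qquad
\omega(1,1,a)-a\le1+\frac1{4a}<1.30991.\qedhere
\]
\end{proof}

The expression $\mu(a,b)$ is the same trade-off as for dynamic matrix inverse with
entry updates and entry queries \cite{BNS19}. If only square matrix multiplication
is used, the choice $a=b=1/2$ gives $\mu\le(\omega+1)/2$. So Strassen's algorithm
already yields subquadratic measurements.

\subsection{Circuits with a Known Layout}
\label{sec:layout}

A \emph{layout} of length $\ell$ is a sequence of $\ell$ pairs of qubits, given to
the simulator at the start. In step $i$ the controller may apply any gate within
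the $i$-th pair, measure one qubit of that pair, or do nothing. It still makes this
choice online. We use a data structure that exploits this knowledge, also proven in
Appendix~\ref{sec:appendix}.

\begin{lemma}
\label{lem:layout}
Consider at most $N$ steps, each consisting of $O(1)$ calls to \textsc{Add},
\textsc{Toggle}, \textsc{Pivot} and \textsc{Query}. Suppose that between any two
steps, and for every $t$, we can list in $O(t+\sqrt N)$ time a set that contains
all indices used in the next $t$ steps. Then all steps can be executed online, and
the final matrix exported, in $O(N^{\omega+\eps})$ total time.
\end{lemma}

\begin{theorem}
\label{thm:layout}
Given a layout of length $\ell$, the online simulation problem can be solved with
error $\ell2^{1-\sqrt n}$ in $O((n+\ell)n^{\omega-1+\eps})$ time. The initial state
may be $\ket{0^n}$ or any given graph state.
\end{theorem}

\begin{proof}
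Pass to a real circuit and apply Theorem~\ref{thm:reduction}, ending an epoch after
every $n$ steps of the layout. Consider the next $t$ steps within an epoch. They
involve the at most $2t$ qubits named by the layout, the extra qubit of the real
encoding, and at most the next $t$ ancillas. Each measurement reads the first
$\rho$ live columns of $\mM$ and deletes at most one of them. So only the first
$t+\rho$ columns that are live now can be used. These are $O(t+\sqrt N)$ indices,
and we can list them by keeping the live columns in a linked list. By
Lemma~\ref{lem:layout}, each of the $\lceil\ell/n\rceil$ epochs takes
$O(n^{\omega+\eps})$ time. The error bound follows from $m,h\le\ell$.
\end{proof}

\subsection{Few Non-Clifford Gates}
\label{sec:magic}

A gate $\gT=\diag(1,e^{i\pi/4})$ can be implemented with one copy of the state
$\gT\gH\ket0$, one measurement and $O(1)$ adaptively chosen Clifford gates
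\cite{BK05}. To handle $t$ such gates, it therefore suffices to let $t$ qubits
start in an arbitrary state. As in \cite{BSS16}, we show that each measurement is
either a coin flip or a Pauli measurement on a small register. In this subsection
only, we count arithmetic on real numbers, and sampling a bit with a given bias, as
unit-cost operations.

\begin{corollary}
\label{cor:magic}
Let $1\le t\le\sqrt n/4-1$. Suppose that $t$ of the $n$ qubits start in an
arbitrary state, given by its $2^t$ amplitudes, and the others start in $\ket0$.
Then $g$ gates and $m$ measurements can be simulated online with error
$3m2^{-\sqrt n/2}$ in time
\[
O\bigl(n^2+2^t+gn+mt(n^{1.31}+2^t)\bigr).
\]
\end{corollary}

\begin{proof}
In the real encoding, the initial state is $\varphi\otimes\ket{0\cdots0}$ for a real
state $\varphi$ on $d=t+1$ qubits. We add $d$ reference qubits and use
Theorem~\ref{thm:online} to maintain a stabilizer state
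\[
\Psi=2^{-d/2}\sum_{s\in\F^d}\ket s\otimes\mE\ket s .
\]
Here $\mE$ is a real matrix with $\mE^\top\mE=\mI$, which we never write down. We
store $\varphi$ explicitly and keep the invariant that the state of the circuit is
$\mE\varphi$. Initially $\Psi$ consists of $d$ Bell pairs and qubits in $\ket0$.
Gates are simply applied to $\Psi$. To measure qubit $j$, let $p=\mathsf{z}_j$ and
distinguish two cases.

Suppose that $e_p+y\in\cS(\Psi)$ for some $y$ supported on the reference qubits.
Let $\tau=\sigma_\Psi(e_p+y)$, and view $P(y)$ as an operator on $d$ qubits. The
equation $(P(y)\otimes Z_j)\Psi=(-1)^\tau\Psi$ says
$Z_j\mE P(y)^\top=(-1)^\tau\mE$. Thus $Z_j\mE=\mE O$ for $O=(-1)^\tau P(y)$, and
$O=\mE^\top Z_j\mE$ is symmetric. So we measure $O$ on $\varphi$, in $O(d2^d)$
operations, and leave $\Psi$ unchanged.

Suppose there is no such $y$. By \eqref{eq:zero},
$\Psi^\top(P(y)\otimes Z_j)\Psi=0$ for all $y$ on the reference qubits. Since the
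$P(y)$ form a basis, $\mE^\top Z_j\mE=\zero$. So the outcome is uniform both for
$\mE\varphi$ and for $\Psi$. We measure qubit $j$ of $\Psi$ and return the outcome
$r$. This replaces $\mE$ by $(I+(-1)^rZ_j)\mE/\sqrt2$, which again has orthonormal
columns and maps $\varphi$ to the correct state.

To find the case, we query row $p$ and the $2d$ reference rows of $\mM$ at the first
$\rho$ live columns. By Gaussian elimination, in $O(d^2\rho)=O(dn)$ time, we look
for a $y$ such that $e_p+y$ is orthogonal to these columns. Every valid $y$ passes
this test. By the invariant in the proof of Theorem~\ref{thm:reduction}, in a run
in which the cases are always chosen correctly, some invalid $y$ passes a given
test with probability at most $4^d2^{-\rho}\le2^{-\sqrt n/2}$. A union bound gives
the claimed error. Finally $\tau=(e_p+y)^\top\mQ(e_p+y)$ is read from a submatrix of
$\mQ$ of size $2d+1\le\rho$. In total a measurement makes $O(d)$ queries.
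\end{proof}

\subsection{Hardness from Linear Systems}
\label{sec:lower}

The next theorem needs only a very weak form of correctness. Call a randomized
simulator \emph{plausible} if, for every initial graph state, every layout and every
fixed sequence of operations revealed online, it returns with probability at least
$1-10^{-4}$ a string of outcomes whose quantum probability is nonzero. For large $n$
and $\ell=O(n)$, the simulator of Theorem~\ref{thm:layout} has this property.

\begin{theorem}
\label{thm:lower}
Given an invertible $\mA\in\F^{n\times n}$ and vectors $u,v\in\F^n$, the bit
$u^\top\mA^{-1}v$ can be computed with probability at least $2/3$ in $O(\nnz(\mA))$
time plus $O(1)$ runs of any plausible simulator. Each run starts from a graph with
$O(n)$ vertices and $O(\nnz(\mA))$ edges and has a layout of length $O(n)$.
\end{theorem}

This has two consequences. First, suppose that $O(n)$ steps of a known layout on a
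given graph state could be simulated in $O(n^\gamma)$ total time, with
$2\le\gamma<\omega$. Then $u^\top\mA^{-1}v$ could be computed polynomially faster
than a matrix product. Second, a graph state with $O(n)$ edges can be prepared from
$\ket{0^n}$ by $O(n)$ gates. So a simulator with $O(n^{2-\eps})$ initialization time
and $O(n^{1-\eps})$ amortized time per operation would compute $u^\top\mA^{-1}v$ in
$O(n^{2-\eps})$ time whenever $\nnz(\mA)=O(n)$. This would beat Wiedemann's
quadratic bound \cite{Wie86}. We know of no algorithm of either kind.

The proof follows the rewinding strategy of Grier and Schaeffer \cite{GS20}. It uses
a version of the Mermin--Peres magic square \cite{Mer90,Per90} in which every line
(row or column) belongs to a graph state.

\begin{lemma}
\label{lem:square}
There are nine observables $O_{ij}$, $i,j\in\{1,2,3\}$, of the form $\pm P(y)$ on four
qubits, and a graph $\Gamma_L$ on four vertices for each line $L$ of the $3\times3$
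array, with the following properties.
\begin{enumerate}[label=(\alph*),nosep]
\item The observables in a line commute. Their product is $-I$ for the third column
and $I$ for the other five lines.
\item The state $\ket{\Gamma_L}$ is an eigenvector of all three observables in $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O_{11}=X_1$, $O_{22}=Z_1X_2$, $O_{12}=X_3$ and $O_{21}=Z_3X_4$. Among these, only
the pairs $\{O_{11},O_{22}\}$ and $\{O_{12},O_{21}\}$ anticommute. Put
$O_{3j}=O_{1j}O_{2j}$ for $j=1,2$ and $O_{i3}=O_{i1}O_{i2}$ for $i=1,2,3$. Each of
these is a product of two commuting symmetric involutions, so it is a symmetric
involution. Moreover $O_{13}O_{23}=O_{11}O_{12}O_{21}O_{22}=-O_{33}$, which proves
(a).

Let $\pm P(a,b)$ and $\pm P(a',b')$ be the first two observables of a line $L$. The
vectors $a,a'$ are linearly independent, because the $X$-parts of
$O_{11},O_{22},O_{12},O_{21}$ are the four unit vectors. The observables are
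symmetric and commute, so $a^\top b=a'^\top b'=0$ and $a^\top b'=a'^\top b$. Extend
$a,a'$ to a basis of $\F^4$. The equations just stated allow us to define an
alternating bilinear form that pairs $a$ with any $w$ to $b^\top w$, pairs $a'$ with
any $w$ to $b'^\top w$, and pairs the last two basis vectors to zero. Its matrix
$\Gamma_L$ in the standard basis is symmetric with zero diagonal, and it satisfies
$\Gamma_La=b$ and $\Gamma_La'=b'$. Now (b) follows from \eqref{eq:graph}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\beta=u^\top\mA^{-1}v$. We describe one trial, which makes nine runs.

\paragraph{The graph}
There are four \emph{core} vertices $1,\dots,4$. For each of the six pairs
$e=\{i,j\}$ with $i<j$, choose $w_e\in\F^n$ and $r_e\in\F$ uniformly and let
$v_e=\mA w_e+r_ev$. Add two new sets of $n$ vertices, joined to each other according
to $\mA$. Join $i$ to the first set according to $v_e$, and $j$ to the second set
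according to $u$. If $s$ denotes the bits of the core and $x,x'$ those of the two
new sets, then this gadget contributes
\[
x^\top\mA x'+s_i\,v_e^\top x+s_j\,u^\top x'
\]
to the exponent in the graph state. The graph has $12n+4$ vertices. Since
$\nnz(\mA)\ge n$, it has $O(\nnz(\mA))$ edges and is built in $O(\nnz(\mA))$ time.

\paragraph{First stage}
Apply $\gH$ to every qubit outside the core and measure it. Suppose the two sets of
gadget $e$ give the outcomes $\alpha$ and $\alpha'$. Up to normalization, the gadget
multiplies the amplitude of $\ket s$ by
\[
\sum_{x,x'}(-1)^{x^\top(\mA x'+s_iv_e+\alpha)+(s_ju+\alpha')^\top x'}
=2^n(-1)^{(s_ju+\alpha')^\top\mA^{-1}(s_iv_e+\alpha)} .
\]
The only nonlinear term in the last exponent is $s_is_j\,u^\top\mA^{-1}v_e$. So for
all outcomes, the core is in the state $\ket\Gamma$ up to $Z$ operators and a global
sign, where
\[
\Gamma_e=u^\top\mA^{-1}v_e=u^\top w_e+r_e\beta .
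\]
For $\lambda\in\F$ we compute the candidate graph
$\Gamma^{(\lambda)}_e=u^\top w_e+r_e\lambda$. Then $\Gamma^{(\beta)}=\Gamma$, and
$\Gamma^{(1+\beta)}_e=\Gamma_e+r_e$ for all $e$.

\paragraph{Second stage}
Each $O_{ij}$ can be measured with $O(1)$ operations on the core. By inserting idle
steps, we give these nine circuits a common layout. We run the simulator nine times
\emph{with the same random bits}. Every run performs the first stage and then measures
one $O_{ij}$, obtaining a value $o_{ij}\in\{\pm1\}$. Since the simulator is online,
the outcomes of the first stage are the same in all nine runs.

The product of all $o_{ij}$ is the same whether we take it by rows or by columns. So
for some line the values do not multiply to the sign in Lemma~\ref{lem:square}(a). Let
$L$ be the first such line. If $\Gamma^{(\lambda)}=\Gamma_L$ for some $\lambda$, the
trial answers $1+\lambda$. Otherwise it gives no answer.

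\paragraph{Correctness}
Suppose that all nine runs return outcomes of nonzero probability. We claim that
$\Gamma\ne\Gamma_L$. Otherwise, by Lemma~\ref{lem:square}(b), the state of the core
after the first stage would be an eigenvector of the three observables in $L$. The
returned values would have to be the eigenvalues, and these multiply to the right
sign. This contradicts the choice of $L$. Hence $\Gamma^{(\lambda)}=\Gamma_L$ implies
$\lambda\ne\beta$, and any answer is correct.

Since $\mA$ is invertible, the vectors $v_e$ are uniform and independent of the bits
$r_e$. Both $\Gamma$ and $L$ are determined by the $v_e$ and the random bits of the
simulator. Given these, $\Gamma^{(1+\beta)}$ is a uniformly random graph on four
vertices. So the trial answers with probability at least $1/64$.

We perform $100$ independent trials and return the first answer. The probability of no
answer or a wrong answer is at most $(63/64)^{100}+900\cdot10^{-4}<1/3$.
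\end{proof}

\newpage
\appendix

\section{Appendix}
\label{sec:appendix}

The first proof uses two levels of delayed updates, as in \cite{BNS19}. In addition,
we copy the row and column of each pivot into spare positions. Later row and column
additions can then be applied immediately.

\begin{proof}[Proof of Lemma~\ref{lem:online}]
Let $s=\lceil N^b\rceil$ and $k=\lceil N^a\rceil$. Let $I$ be the index set of $\mW$
and let $K$ be a set of $s$ spare indices. We store a square matrix $\mA$ indexed by
$I\cup K$, matrices $\mU$ and $\mV^\top$ with rows $I\cup K$ and at most $2k$ columns,
and a $K\times K$ matrix $\mC$. With the implicit matrix $\mB=\mA+\mU\mV$, the invariant
is
\begin{align}
\mW=\mB_{I,I}+\mB_{I,K}\,\mC\,\mB_{K,I}.
\label{eq:lazy}
\end{align}
Each spare index is \emph{used} or \emph{free}, and the rows and columns of $\mC$ at
free indices are zero. Initially $\mA$ is $\mW$ padded with zeros, $\mU$ and $\mV$ are
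empty, and all spare indices are free.

For a row addition, we add the corresponding rows of $\mA$ and of $\mU$. This performs
the addition on $\mB_{I,I}$ and $\mB_{I,K}$ and does not change $\mB_{K,I}$, so it
performs the addition on $\mW$. Column additions act on $\mA$ and $\mV$ in the same way.
\textsc{Toggle} changes one entry of $\mA_{I,I}$. All of these take $O(N)$ time.

For \textsc{Query}$(i,J)$, compute the row vector
$w=\mB_{i,K}\mC=(\mA_{i,K}+\mU_{i,\cdot}\mV_{\cdot,K})\mC$ and return
\[
\mW_{i,J}=\mA_{i,J}+w\mA_{K,J}+(\mU_{i,\cdot}+w\mU_{K,\cdot})\mV_{\cdot,J}.
\]
Since $|J|\le s\le k$, this takes $O(sk)$ time.

For \textsc{Pivot}$(i,j)$, take a free index $z$. Copy row $i$ of $\mA$ and of $\mU$ into
row $z$, and copy column $j$ of $\mA$ and of $\mV$ into column $z$. This preserves
\eqref{eq:lazy} because $z$ is free. Now $\mB_{z,I}=\mB_{i,I}$ and
$\mB_{I,z}=\mB_{I,j}$, so
\[
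\mW_{\cdot,j}=\mB_{I,K}(e_z+\mC\mB_{K,j}),\qquad
\mW_{i,\cdot}=(e_z^\top+\mB_{i,K}\mC)\mB_{K,I}.
\]
Hence the pivot is carried out by marking $z$ as used and setting
\[
\mC\leftarrow\mC+(e_z+\mC\mB_{K,j})(e_z^\top+\mB_{i,K}\mC).
\]
This takes $O(N+sk)=O(N^{a+b})$ time.

After $s$ pivots no spare index is free. We then compute $\mB_{I,K}\mC$ and $\mB_{K,I}$
explicitly, in $O(N^{\omega(1,a,b)+\eps})$ time. We append them, padded with zeros, as
$s$ new columns of $\mU$ and $s$ new rows of $\mV$. We set $\mC=\zero$ and free all spare
indices. If $\mU$ now has at least $k$ columns, we also set
$\mA\leftarrow\mA+\mU\mV$ and empty $\mU$ and $\mV$, in $O(N^{\omega(1,1,a)+\eps})$ time.
Both steps preserve \eqref{eq:lazy}. The first is charged to the preceding $s$ pivots and
the second to the preceding $k$ pivots, which gives the amortized bound. Finally,
\textsc{Export} evaluates \eqref{eq:lazy} with $O(1)$ matrix products.
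\end{proof}

The second proof is the recursion over time from \cite{SM10,Har09,BNS19}.

\begin{proof}[Proof of Lemma~\ref{lem:layout}]
Let $K$ be a set of indices. Split $\mW$ into blocks, with $\mW_{11}=\mW_{K,K}$. For a
matrix $\mY$ of size $2|K|$ whose first block is indexed by $K$, define
\[
\Phi(\mY)=
\begin{bmatrix}\mI&\zero\\ \zero&\mW_{21}\end{bmatrix}
\mY
\begin{bmatrix}\mI&\zero\\ \zero&\mW_{12}\end{bmatrix}
+\begin{bmatrix}\zero&\zero\\ \zero&\mW_{22}\end{bmatrix},
\qquad
\mY_0=\begin{bmatrix}\mW_{11}&\mI\\ \mI&\zero\end{bmatrix}.
\]
Then $\Phi(\mY_0)=\mW$ and $\Phi(\mY)_{K,K}=\mY_{K,K}$. Every update with indices in $K$
commutes with $\Phi$. For \textsc{Add} and \textsc{Toggle} this is immediate. For
\textsc{Pivot}$(i,j)$ it follows from
\[
\Phi(\mY)_{\cdot,j}=\diag(\mI,\mW_{21})\,\mY_{\cdot,j},\qquad
\Phi(\mY)_{i,\cdot}=\mY_{i,\cdot}\diag(\mI,\mW_{12}).
\]
So a sequence of operations with indices in $K$ can be executed on $\mY_0$ instead of
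$\mW$, with the same answers to all queries. Applying $\Phi$ to the result gives the new
$\mW$.

We execute $t$ steps on an explicit matrix of size $O(t+\sqrt N)$ as follows. If
$t\le\sqrt N$, we perform each operation directly, in $O(N)$ time. Otherwise we split the
steps into two halves and handle them in order. For each half, we list a set $K$ that
contains its indices, dropping any index that the current matrix does not have. We form
$\mY_0$, execute the half on it recursively, and apply $\Phi$. The matrix $\mY_0$ has size
$2|K|=O(t+\sqrt N)$, with a constant that does not depend on the depth of the recursion.
The procedure is online, since a step is needed only when the recursion reaches it.

Pad the sequence with empty steps to length $N$. The base cases take $O(N^2)$ time in
total. A call with $t>\sqrt N$ spends $O(t^{\omega+\eps})$ time outside of its recursive
calls. Summing over the levels gives
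$\sum_i2^i\cdot O((N/2^i)^{\omega+\eps})=O(N^{\omega+\eps})$.
\end{proof}

\end{document}
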